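\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\diam}{{\rm diam}}
\newcommand{\RCD}{{\rm RCD}}
\newcommand{\LL}{\mathcal{L}}

\begin{document}

\title[Schwarzschild--de Sitter black holes of small mass]{Uniqueness of Schwarzschild--de Sitter black holes of small mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a three dimensional static vacuum solution with positive cosmological constant and two horizons is Schwarzschild--de Sitter, as soon as the area of one horizon is close enough to that of the de Sitter horizon. Nothing is assumed about the other horizon, the lapse, symmetries, or the distance from a model metric. The statement is false with more horizons. The proof combines a blow-up analysis with a criterion valid for all masses: a static solution whose traceless Ricci tensor has negative determinant is covered by a Schwarzschild--de Sitter or a Nariai solution.
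\end{abstract}

\maketitle

\section{Introduction}

The theorem of Israel~\cite{Isr}, in the form given to it by Robinson~\cite{Rob}, identifies the Schwarzschild solution as the only asymptotically flat static vacuum spacetime with a connected nondegenerate horizon. Bunting and Masood-ul-Alam~\cite{BuM} later showed that connectedness is automatic. One would like to know what becomes of these two statements when the cosmological constant $\Lambda$ is positive, so that the asymptotic end is replaced by a cosmological horizon.

The second statement is now known to fail. Static pairs of black holes inside a cosmological horizon were found numerically in~\cite{DGSW}, and configurations with several black holes have been constructed by LeFloch and Rozoy~\cite{LR1,LR2} and by McCormick~\cite{McC}; see also~\cite{Ozu}. The first statement, the uniqueness of the Schwarzschild--de Sitter solution in the presence of a single black hole, is open (see the discussion in~\cite{Far}). Classification results are available in the locally conformally flat case~\cite{Kob,Laf}, near a given model solution~\cite{Hin}, and under curvature pinching~\cite{Amb}. Borghini, Chru\'sciel and Mazzieri~\cite{BCM}, building on~\cite{BM}, proved uniqueness when the maximum set of the lapse separates an outer and an inner region of equal virtual mass. Each of these hypotheses prescribes some feature of the unknown solution in the interior. Here we prove the analogue of Israel's theorem for small masses, under a hypothesis on the area of the cosmological horizon alone.

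\begin{theorem}[Uniqueness of small Schwarzschild--de Sitter black holes]
\label{thm:main}
There exists $\ep>0$ with the following property. Let $(M,g,u)$ be a compact orientable $3$-dimensional static solution with $\Lambda=3$, bounded by exactly two horizons. If one of them has area greater than $4\pi-\ep$, then $(M,g,u)$ is a Schwarzschild--de Sitter solution.
\end{theorem}

Let us explain the terms. A \emph{static solution} consists of a compact connected Riemannian $3$-manifold $(M,g)$ with nonempty boundary and a smooth \emph{lapse} $u$ such that
\begin{equation}
\label{eq:static}
u\,\Ric=\na^2u+3ug\,,\qquad \Delta u=-3u\,,\qquad u>0\ \hbox{ in }M\setminus\pa M\,,\qquad u=0\ \hbox{ on }\pa M\,.
\end{equation}
The components of $\pa M$ are the \emph{horizons}. They are totally geodesic, and on each of them $|\na u|$ is a positive constant $\kappa$, the \emph{surface gravity}. Solutions are identified up to isometries and constant factors in $u$. The Schwarzschild--de Sitter solution of mass $0<m<1/(3\sqrt3)$ is
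\[
g=\frac{dr^2}{u^2}+r^2g_{\mathbb S^2}\,,\qquad u^2=1-r^2-\frac{2m}{r}\,,\qquad r_-\le r\le r_+\,,
\]
where $r_\pm$ are the positive zeros of $u$. Its limits are the de Sitter hemisphere, whose horizon has area $4\pi$, and the Nariai cylinder, whose horizons have area $4\pi/3$. Since $2m=r_+(1-r_+^2)$, the hypothesis of Theorem~\ref{thm:main} says that the mass read off from the cosmological horizon is small. For general $\Lambda$, it is a universal bound on $\Lambda m^2$.

The theorem is not a local rigidity statement. A priori the second horizon could be elongated, or very close to the first one, and the region between them could carry large curvature. The number of horizons cannot be left free, because the solutions of~\cite{LR1,McC} have cosmological horizons of area arbitrarily close to $4\pi$. We stress that our $\ep$ comes from a compactness argument, and that we do not reach the full range of masses.

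The proof does not compare $g$ with a model metric. It is based on the algebraic type of the traceless Ricci tensor $E=\Ric-2g$, through the following result, which has no restriction on the mass or on the number of horizons.

\begin{theorem}[Curvature criterion]
\label{thm:criterion}
Let $(M,g,u)$ be a static solution. If $\det E<0$ on $M$, then $(M,g,u)$ is covered by a Schwarzschild--de Sitter solution or by the Nariai solution.
\end{theorem}

On the Schwarzschild--de Sitter solution the eigenvalues of $E$ are $mr^{-3}(-2,1,1)$, so the hypothesis is an open condition satisfied by the whole family. Theorem~\ref{thm:criterion} is a static version of a theorem of Wu~\cite{Wu} on closed Einstein $4$-manifolds, and the first half of its proof is the argument of LeBrun~\cite{LeB}; see also~\cite{BGL}.

Most of our work goes into verifying this hypothesis. Along a sequence of solutions whose cosmological horizons have area tending to $4\pi$, we show that the black hole shrinks to a point and, after rescaling, converges to a Schwarzschild solution. This is where we use that there is only one black hole. At all larger scales the geometry becomes one of constant curvature, so that $E$ tends to zero and its type is lost in the limit. We recover it by normalizing $E$ separately at each scale, and showing that every limit is the Coulomb field of a point mass.

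The paper is organized as follows. Section~\ref{sec:estimates} collects estimates for the lapse, and Section~\ref{sec:criterion} contains the proof of Theorem~\ref{thm:criterion}. In Section~\ref{sec:Liouville} we classify the possible limits of $E$. The blow-up analysis and the proof of Theorem~\ref{thm:main} occupy Section~\ref{sec:blowup}. Section~\ref{sec:open} discusses what remains open.

\section{Estimates for the lapse}
\label{sec:estimates}

\subsection{Preliminaries}
Let $(M,g,u)$ be a static solution and set $P=|\na u|^2+u^2$. The scalar curvature equals $6$, and
\begin{equation}
\label{eq:basic}
\na^2u=u(E-g)\,,\qquad {\rm div}\,E=0\,,\qquad \na P=2u\,E(\na u)\,.
\end{equation}
The metric $\bar g=g+u^2d\theta^2$ satisfies $\Ric_{\bar g}=3\bar g$. If $\theta$ is taken modulo $2\pi/\kappa$, it extends analytically across a horizon of surface gravity $\kappa$, which becomes the fixed surface of the rotation $\pa_\theta$, see~\cite{Chr,Amb}. The period depends on the horizon, but all the objects we use are independent of $\theta$. On such functions the Laplacian of $\bar g$ is
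\[
\LL=\Delta+\langle\na\log u,\na\,\cdot\,\rangle\,,
\]
and the volume per unit of $\theta$ is the measure $\mu=u\,dV$. Under the identification $X\mapsto u\,d\theta\wedge X+*X$ of $TM$ with $\Lambda^+$, the self-dual Weyl curvature of $\bar g$ is $W^+=-E$. In particular, $-E$ satisfies the linear elliptic equation $\delta W^+=0$.

Since $\pa M$ is totally geodesic, the interior of $M$ is geodesically convex, and there the $4$-dimensional Bakry--\'Emery tensor $\Ric-\na^2u/u$ of $\mu$ equals $3g$. Hence $(M,g,\mu)$ is an $\RCD(3,4)$ space~\cite{EKS}. Its diameter is at most $\pi$, the distance $d_q$ from an interior point satisfies $\LL d_q\le3/d_q$, and for every $x\in M$
\begin{equation}
\label{eq:BG}
r\mapsto \frac{\mu(B_r(x))}{V(r)}\quad\hbox{is nonincreasing,}\qquad\hbox{where}\quad V(r)=\int_0^r\sin^3t\,dt\,.
\end{equation}
To look at a solution \emph{at scale $s$} means to replace $g$ by $s^{-2}g$ and $u$ by a constant multiple; this turns $\Lambda$ into $3s^2$. Such rescalings subconverge, in the pointed measured Gromov--Hausdorff sense, to $\RCD$ spaces~\cite{EKS}. We will use three rigidity theorems for the limits.
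\begin{itemize}
\item[(R1)] An $\RCD(0,4)$ space containing a line splits off a factor $\R$ with its Lebesgue measure~\cite{Gig}.
\item[(R2)] An $\RCD(0,4)$ space in which $\mu(B_r(x))/r^4$ is constant is a metric measure cone with vertex $x$~\cite{DG}.
\item[(R3)] An $\RCD(3,4)$ space containing a point at distance $\pi$ from $x$ is a spherical suspension with pole $x$~\cite{Ket}.
\end{itemize}

Let $\nu$ be the unit normal and $K$ the Gauss curvature of a horizon. The Gauss equation and the invariance of $W^+$ under the rotation show that, on the horizon,
\begin{equation}
\label{eq:horizon}
E=\frac{K-1}{2}\,(g-3\,\nu\otimes\nu)\,.
\end{equation}
We also recall the well known fact that a solution is determined by its horizon. Here the solution need not be compact, and $\Lambda=0$ is allowed.

\begin{lemma}
\label{lem:horizon}
Near a point of a horizon, a static solution is determined by $\Lambda$, $\kappa$ and the metric of the horizon. In particular, if $\Lambda=3$ and $K$ is a constant greater than $1$, then $g$ is locally conformally flat. If $\Lambda=0$ and $K\equiv0$, then $g$ is flat.
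\end{lemma}

\begin{proof}
In Gaussian coordinates $g=ds^2+\gamma_s$ the equations give
\[
\gamma''+\frac{u'}{u}\gamma'=2\Ric_\gamma-\frac{2\na_\gamma^2u}{u}-2\Lambda\gamma+Q(\gamma')\,,\qquad u''+\tfrac12({\rm tr}_\gamma\gamma')\,u'+\Delta_\gamma u=-\Lambda u\,,
\]
with $Q$ quadratic. Write $\gamma=\sum\gamma_ks^k$ and $u=\sum u_ks^k$, where $\gamma_1=0$, $u_0=0$ and $u_1=\kappa$. For $k\ge2$, the terms of order $s^{k-2}$ express $k^2\gamma_k$ and $k(k-1)u_k$ through coefficients of lower order. The first claim follows by analyticity. The others follow by comparison with the Schwarzschild--de Sitter, Nariai and flat solutions, and by analytic continuation.
\end{proof}

\subsection{Three estimates}
The first estimate is due to Anderson~\cite{And00} when $\Lambda=0$, and his proof applies here.

\begin{lemma}
\label{lem:interior}
There are universal constants such that, with $d=\dist(\cdot,\pa M)$,
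\[
|\na\log u|\le C\,d^{-1}\,,\qquad |\na^kE|\le C_k\,d^{-2-k}\,.
\]
\end{lemma}

\begin{proof}
The function $\phi=\log u$ satisfies $\LL\phi=-3$, and its $\bar g$-Hessian equals $|\na\phi|^2$ in the unit direction of $\pa_\theta$. The Bochner formula gives $\LL|\na\phi|^2\ge2|\na\phi|^4$. The first bound follows from the maximum principle, using a cutoff built from $d_q$. The Ricci tensor of $u^2g$ is $2\,d\phi\otimes d\phi+6g$. In dimension three this bounds the curvature of $u^2g$ at scale $d$, after normalizing $u$ at the point under consideration. Elliptic regularity in harmonic coordinates, on a ball lifted by the exponential map, then gives the remaining bounds.
\end{proof}

The second estimate bounds the lapse in regions whose geometry is unknown.

\begin{lemma}
\label{lem:sup}
Let $\Omega\subset M$ be compact, and suppose that $s\le d_q\le Ls$ on $\Omega$ for some interior point $q$. Then $\max_\Omega u\le e^{L^5s^2}\sup_{\pa\Omega\setminus\pa M}u$.
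\end{lemma}

\begin{proof}
We have $\LL d_q^{-3}\ge3d_q^{-5}$ in the barrier sense. Hence $\log u+L^5s^5d_q^{-3}$ is $\LL$-subharmonic on $\Omega$, and it tends to $-\infty$ on $\pa M$.
\end{proof}

For the third estimate we use the operator $\mathcal Ef=u^{-1}{\rm div}(u^{-1}\na f)$. By~\eqref{eq:basic},
\begin{equation}
\label{eq:EP}
\mathcal E(u^2)=-6\,,\qquad \mathcal EP=2|E|^2\,.
\end{equation}
In particular, $P$ is bounded by the square of the largest surface gravity, as in~\cite{BGH}. The next result is a local variant of the gradient estimates of~\cite{AM,BM}. It becomes sharp on the Schwarzschild solution as $\tau\to1/4$ and $\eta\to0$.

\begin{proposition}[Gradient estimate]
\label{pro:gradient}
For $\tau\in(1/4,1]$ and $\eta\in(0,1)$ there is $C=C(\tau,\eta)$ with the following property. Let $\Omega$ be a compact neighborhood of a horizon $\Sigma$ with surface gravity $\kappa$, and let $u\le U$ on $\Omega$. Suppose that $\kappa\ge CU$, and that $P\le\eta^{1/\tau}\kappa^2$ on the rest of the boundary of $\Omega$, other horizons included. Then
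\[
P^\tau\le\kappa^{2\tau}\Big(1-(1-\eta)\frac{u^2}{U^2}\Big)\quad\hbox{in }\Omega\,,\qquad K\ge\frac{1-\eta}{\tau}\,\frac{\kappa^2}{U^2}\quad\hbox{on }\Sigma\,.
\]
\end{proposition}

\begin{proof}
Since $E$ is traceless, $|E(\na u)|^2\le\frac23|E|^2P$. Thus~\eqref{eq:basic} and~\eqref{eq:EP} give $\mathcal EP\ge\frac34|\na P|^2/(u^2P)$, that is,
\[
\mathcal E(P^\tau)\ge\Big(1-\frac1{4\tau}\Big)\frac{|\na P^\tau|^2}{u^2P^\tau}\,.
\]
Let $b=(1-\eta)\kappa^{2\tau}/U^2$ and $G=P^\tau+bu^2$. On the boundary of $\Omega$ we have $G\le\kappa^{2\tau}$. Suppose that $G$ has a larger maximum at an interior point. There $P>\eta^{1/\tau}\kappa^2$, so that $|\na u|^2\ge P/2$ if $C$ is large. Using $\na P^\tau=-2bu\na u$, we obtain
\[
0\ge\frac{\mathcal EG}{b}\ge\Big(4-\frac1\tau\Big)\frac{b\,|\na u|^2}{P^\tau}-6\ge c(\tau,\eta)\frac{\kappa^2}{U^2}-6\,,
\]
with $c(\tau,\eta)>0$. This is impossible for large $C$, which proves the first inequality. By~\eqref{eq:basic} and~\eqref{eq:horizon}, $P=\kappa^2-(K-1)u^2+o(u^2)$ near $\Sigma$, and the second inequality follows from the first.
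\end{proof}

\section{A curvature criterion for the classification of static solutions}
\label{sec:criterion}

In this section we prove Theorem~\ref{thm:criterion}. The assumption means that $W^+=-E$ has one positive eigenvalue $\alpha$ and two negative ones. Set
\[
f=\alpha^{-1/3}\,,\qquad \hat g=f^{-2}\bar g\,.
\]
In the first two steps, all quantities refer to $\hat g$ unless otherwise stated. We write $W$ for its self-dual Weyl curvature and $\hat R$ for its scalar curvature. The positive eigenvalue of $W$ is $\hat\alpha=f^2\alpha=1/f$. Let $\omega$ be a corresponding eigenform with $|\omega|^2=2$. It is defined up to sign, which is irrelevant in quadratic expressions.

We integrate $\theta$-invariant functions over $M$, against the $\hat g$-volume per unit of $\theta$. The divergence of a smooth invariant vector field has zero integral, because its flux through $\{u=t\}$ is $O(t)$. We may therefore integrate by parts as on a closed manifold, even though the surface gravities may be different.

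\smallskip
\noindent\emph{Step 1: the metric $\hat g$ is K\"ahler.}
We follow~\cite{LeB}. The equation $\delta W^+=0$ for $\bar g$ becomes $\delta(fW)=0$ for $\hat g$, and it implies the Weitzenb\"ock formula~\cite{Der,LeB}
\[
0=\na^*\na(fW)+\frac{\hat R}2fW-6fW\circ W+2f|W|^2I\,.
\]
We pair it with $\omega\otimes\omega$ and integrate. Since $\na\omega\perp\omega$ and $W$ is negative on $\omega^\perp$,
\[
\langle fW,\na^*\na(\omega\otimes\omega)\rangle=2\langle\omega,\na^*\na\omega\rangle-2f\sum_iW(\na_i\omega,\na_i\omega)\ge2|\na\omega|^2\,.
\]
As $|W|^2\ge\frac32\hat\alpha^2$, the remaining terms contribute at least $\hat R-6\hat\alpha$. Hence
\[
0\ge\int\big(2|\na\omega|^2+\hat R-6\hat\alpha\big)\,.
\]
On the other hand, the Weitzenb\"ock formula for self-dual forms reads
\[
0\le\int\big(|d\omega|^2+|\delta\omega|^2\big)=\int\Big(|\na\omega|^2+\frac23(\hat R-6\hat\alpha)\Big)\,.
\]
Together these give $\na\omega=0$. Thus $\hat g$ is locally K\"ahler, and in particular $\hat R=6\hat\alpha$.

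\smallskip
\noindent\emph{Step 2: the horizons are round.}
The reflection $\theta\mapsto-\theta$ preserves $\hat g$ and sends $\omega$ to a parallel anti-self-dual form. Therefore $\hat g$ is locally a product of two surfaces. The first factor is spanned by $\pa_\theta$ and the negative eigendirection of $E$. By~\eqref{eq:horizon}, on a horizon $\Sigma$ we have $K>1$, $\alpha=K-1$, and this eigendirection is the normal. So $\Sigma$ is a compact leaf of the second factor.

Since $\bar g=\hat\alpha^{-2}\hat g$ is Einstein, the tensor $\Ric_{\hat g}+2\na^2\hat\alpha/\hat\alpha$ is pure trace. Restricting it to $\Sigma$, we see that the gradient of $\hat\alpha|_\Sigma$ is a conformal vector field of $(\Sigma,\hat g)$. The curvature of the first factor is constant along $\Sigma$. Thus $\hat R=6\hat\alpha$ shows that the Gauss curvature $\hat K$ of $(\Sigma,\hat g)$ differs from $3\hat\alpha$ by a constant. The Kazdan--Warner identity~\cite{BE} yields
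\[
0=\int_\Sigma\langle\na\hat K,\na\hat\alpha\rangle=3\int_\Sigma|\na\hat\alpha|^2\,,
\]
with gradients taken along $\Sigma$. Hence $K=1+\hat\alpha^3$ is constant.

\smallskip
\noindent\emph{Step 3: conclusion.}
By Lemma~\ref{lem:horizon}, $g$ is locally conformally flat. The classification of Kobayashi and Lafontaine~\cite{Kob,Laf} states that such a solution is covered by the de Sitter, the Nariai or a Schwarzschild--de Sitter solution. The first case is excluded because $E\ne0$. \qed

\section{Liouville theorems on the model spaces}
\label{sec:Liouville}

A \emph{model} is one of the following solutions, together with a marked point $o$, possibly on the boundary:
\begin{itemize}
\item the space $\R^3$, with $u=1$;
\item the half-space $\R^3_+$, with $u$ equal to the distance $d$ from the boundary;
\item a hemisphere of radius $a\ge1/\pi$, with $u=a\sin(d/a)$.
\end{itemize}
Up to normalization of the lapse, every sequence of models has a subsequence converging to a model. The associated Einstein manifolds are $\R^4$ and round $4$-spheres. Let $\rho$ be the distance from $o$.

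A \emph{field} on a model is a traceless symmetric endomorphism $\Phi$, defined away from $o$, such that the corresponding $\theta$-invariant endomorphism of $\Lambda^+$ is smooth, across the horizon as well, and satisfies $\delta\Phi=0$. This equation is conformally invariant: $f^3\Phi$ solves it for the metric $f^{-2}\bar g$. The Weitzenb\"ock formula and the refined Kato inequality of Gursky and LeBrun~\cite{GL} give, where $\Phi\ne0$,
\begin{equation}
\label{eq:Kato}
\Delta_{\bar g}|\Phi|^{1/3}\ge\frac{R_{\bar g}}6\,|\Phi|^{1/3}\,.
\end{equation}

Every model carries a \emph{Coulomb field} $\mathcal C$. On $\R^3$ it is $\rho^{-3}(I-3\nu\otimes\nu)$, where $\nu=\na\rho$. If $o$ is an interior point of one of the other models, the metric $u^{-2}g$ is hyperbolic, and we set
\[
\mathcal C=(u\sinh\sigma)^{-3}(I-3\nu\otimes\nu)\,,
\]
where $\sigma$ is the hyperbolic distance from $o$ and $\nu$ is the unit vector in the direction of $\na\sigma$. When $o$ is the pole of the unit hemisphere, this is the derivative at $m=0$ of the tensor $E$ of the Schwarzschild--de Sitter family. The other cases are its conformal images. If $o$ lies on the boundary, we map the model conformally to $\R^3_+$, sending $o$ to infinity. Then $\mathcal C$ is the field that corresponds to the constant field $I-3\nu\otimes\nu$, with $\nu$ normal to the boundary.

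In all cases $\det\mathcal C<0$ everywhere. On $\R^3_+$ we have $|\mathcal C|=c\rho^{-6}$ if $o$ is on the boundary. If $o$ is interior, with mirror image $\bar o$, then $|\mathcal C|=c\,|x-o|^{-3}|x-\bar o|^{-3}$.

\begin{proposition}[Liouville theorem]
\label{pro:Liouville}
Let $k=3$ if $o$ is an interior point, and $k=6$ otherwise. Let $\Phi$ be a field with $|\Phi|=O(\rho^{-\gamma})$ as $\rho\to0$ and, if the model is noncompact, $|\Phi|=O(\rho^{-5/2})$ as $\rho\to\infty$.
\begin{itemize}
\item[$(i)$] If $\gamma<k$, then $\Phi=0$.
\item[$(ii)$] If $\gamma<k+1$, then $\Phi$ is a constant multiple of $\mathcal C$.
\end{itemize}
\end{proposition}

\begin{proof}
The orbit of $o$ in the $4$-manifold is a curve if $k=3$ and a point if $k=6$. Its Green potential $G$ for the conformal Laplacian is positive and comparable to $\rho^{-k/3}$ near $o$. If $\gamma<k$, then~\eqref{eq:Kato} and the maximum principle give $|\Phi|^{1/3}\le t\,G$ for every $t>0$. This proves $(i)$.

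To prove $(ii)$ we may take $\gamma>k$. Suppose that $o$ is interior. The metric $u^{-2}\bar g$ is the product of $d\theta^2$ with $g_0=u^{-2}g$, which has constant curvature $-c$, with $c\in\{0,1\}$. For this product, the field equation says that $u^3\Phi$ is a traceless Codazzi tensor of $g_0$. The punctured space is simply connected, so
\[
u^3\Phi=\na^2\psi-c\,\psi g_0\,,\qquad \Delta\psi=3c\,\psi\,,
\]
for some function $\psi$, where the operators are those of $g_0$. Integrating twice gives $\psi=O(\rho^{2-\gamma})=o(\rho^{-2})$. Hence $\psi$ is the sum of a smooth function and a multiple of the radial fundamental solution. It follows that $\Phi-t\,\mathcal C$ is bounded near $o$ for some $t\in\R$, and $(i)$ applies.

Suppose now that $o$ is on the boundary. Sending $o$ to infinity, we obtain a field on $\R^4$ of size $O(|x|^{\gamma-6})=o(|x|)$ at infinity. If the model is a half-space, this field is defined away from the origin, where it is $O(|x|^{-7/2})$. By~\eqref{eq:Kato} it is then bounded near the origin. Its Cartesian components are harmonic, so the singularity is removable and the field is constant. Being invariant under the rotation, it is a multiple of $I-3\nu\otimes\nu$.
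\end{proof}

\section{Blow-up analysis and proof of the uniqueness theorem}
\label{sec:blowup}

Throughout this section, $(M_j,g_j,u_j)$ is a sequence of orientable static solutions with two horizons $\Sigma_0$ and $\Sigma_1$, such that $\liminf|\Sigma_0|\ge4\pi$. We normalize the surface gravity of $\Sigma_0$ to be $1$, and call $\kappa_1$ that of $\Sigma_1$. We pass to subsequences freely, and often omit the index $j$.

Integrating $\Delta u=-3u$ gives $3\mu(M)=|\Sigma_0|+\kappa_1|\Sigma_1|$. For $x\in\Sigma_0$, the ratio in~\eqref{eq:BG} tends to $\pi$ as $r\to0$, and it equals $3\mu(M)/4$ at $r=\pi$. Therefore
\begin{equation}
\label{eq:volume}
1-o(1)\le\frac{|\Sigma_0|}{4\pi}\le\frac{\mu(B_r(x))}{\pi V(r)}\le1\qquad\hbox{for all }x\in\Sigma_0\,,\ 0<r\le\pi\,.
\end{equation}
By~\cite[Theorem B]{Amb}, both horizons are spheres, and at most one is unstable as a minimal surface. Since $\int_{\Sigma_0}\Ric(\nu,\nu)=3|\Sigma_0|-4\pi>0$, the horizon $\Sigma_1$ is stable. A stable minimal sphere in a $3$-manifold of scalar curvature $6$ has diameter at most $2\pi/3$~\cite{SY}, so
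\begin{equation}
\label{eq:diam}
\diam\,\Sigma_1\le2\pi/3\,.
\end{equation}
We set $d_j=\dist(\Sigma_0,\Sigma_1)$. We will not need to exclude that $d_j\to0$.

\subsection{The geometry near the cosmological horizon}

\begin{proposition}
\label{pro:outer}
Let $x_j\in\Sigma_0$ and $s_j=\dist(x_j,\Sigma_1)$. Then a subsequence of $(M_j,s_j^{-2}g_j,s_j^{-1}u_j,x_j)$ converges to a hemisphere or to a half-space, and $x_j$ converges to a boundary point. The convergence is smooth on compact subsets of the complement of the limit of $\Sigma_1$.
\end{proposition}

\begin{proof}
Take $\theta$ modulo $2\pi$. The $\bar g$-ball of radius $r<s_j$ around $x_j$ is smooth, and has volume $2\pi\mu(B_r(x_j))$. By~\eqref{eq:volume}, this is almost the volume of a ball of the same radius in $\mathbb S^4$. An Einstein ball of almost maximal volume is, at its own scale, smoothly close to a ball of constant curvature on the concentric ball of half the radius; see~\cite{And90,Col} and~\cite[Section 7]{CC}. The Killing fields $\pa_\theta$ converge to a rotation of unit speed. Hence the claim holds on $B_{s_j/2}(x_j)$.

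Let $(X,x)$ be a measured Gromov--Hausdorff limit. By~\eqref{eq:volume}, it satisfies the hypothesis of (R2) if $s_j\to0$, and that of (R3), after a rescaling, otherwise. So $X$ is a cone or a suspension centered at $x$. As it agrees with the model near $x$, it agrees with it everywhere.

Consider a point of $X$ outside the limit of $\Sigma_1$. If it is a limit of points of $\Sigma_0$, the convergence nearby is smooth by the first paragraph. Otherwise Lemma~\ref{lem:interior} applies. There is no collapsing because $X$ is $3$-dimensional, so the metrics converge smoothly. The lapses converge because the measures do.
\end{proof}

Next we show that the black hole is small, also in comparison with its distance from the cosmological horizon.

\begin{proposition}
\label{pro:small}
There is $c_0>0$ such that $\max_{\Sigma_0}\dist(\cdot,\Sigma_1)\ge c_0$. Moreover, $\kappa_1\to\infty$ and $\diam\,\Sigma_1/d_j\to0$.
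\end{proposition}

\begin{proof}
Suppose that the first claim fails, and fix $x\in\Sigma_0$. By~\eqref{eq:diam}, $\pa M$ lies within distance $2\pi/3+o(1)$ of $x$. By~\eqref{eq:volume}, there are points $y$ with $\dist(x,y)\to\pi$, and for fixed $r$
\[
\mu(B_r(y))\le\mu(M)-\mu\big(B_{\dist(x,y)-r}(x)\big)\le\pi V(r)+o(1)\le r^4+o(1)\,.
\]
On the other hand, $\dist(y,\pa M)>1$ for large $j$. Lemma~\ref{lem:interior}, the $3$-dimensional Bishop--Gromov inequality and~\eqref{eq:BG} then give
\[
\mu(B_r(y))\ge c\,r^3\mu(B_{1/2}(y))\ge c'r^3\qquad\hbox{for }r\le1/2\,.
\]
This is a contradiction for small $r$.

Now take a shortest geodesic from $\Sigma_0$ to $\Sigma_1$, and apply Proposition~\ref{pro:outer} at its initial point. The limit geodesic is normal to the boundary and minimizes the distance from the nearby boundary points. So the lapse of the model is positive at its final point. The rescaled lapses converge along the geodesic away from the final point, and they vanish at the final point. Hence $\max|\na u_j|\to\infty$. Since $P\le\max\{1,\kappa_1^2\}$, we get $\kappa_1\to\infty$.

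By the first claim and Proposition~\ref{pro:outer}, $u_j$ is uniformly bounded on an interior ball of fixed radius. Applying Lemma~\ref{lem:sup} to the complement of a smaller concentric ball, we find $u_j\le C$ on $M_j$. Proposition~\ref{pro:gradient} with $\Omega=M$ now gives $K\ge c\kappa_1^2$ on $\Sigma_1$. By the Bonnet--Myers theorem, $\diam\,\Sigma_1\to0$.

It remains to treat the case $D_j=d_j+\diam\,\Sigma_1\to0$. As $\Sigma_0$ is connected, there is $x_j\in\Sigma_0$ with $\dist(x_j,\Sigma_1)=D_j$. Then $\Sigma_1$ lies within distance $2D_j$ of $x_j$. Let $\Omega$ be the closed ball of radius $3D_j$ around $x_j$. By Proposition~\ref{pro:outer}, we have $u\le CD_j$ and $P\le C$ on the part of its boundary other than $\Sigma_1$. Lemma~\ref{lem:sup} gives $u\le CD_j$ on $\Omega$. Proposition~\ref{pro:gradient} then gives $\diam\,\Sigma_1\le CD_j/\kappa_1=o(D_j)$, and the last claim follows.
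\end{proof}

\subsection{The geometry near the black hole}

Fix $p\in\Sigma_1$ and let $\rho=\dist(\cdot,p)$. We say that a scale $r\le1$ is \emph{$\delta$-regular} if the following two conditions hold. First, $\Sigma_1\subset B_{\delta r}(p)$. Second, at scale $r$, the region $\{\delta r\le\rho\le r/\delta\}$ is $\delta$-close to the corresponding region of some model. Closeness is measured in $C^{[1/\delta]}$ for the metric and the lapse, and in $C^0$ for $\rho$. The lapse of the model is normalized to have maximum $1$ on the unit ball around $o$.

On $\Sigma_0$, the distance from $\Sigma_1$ takes every value between $d_j$ and $\max\{d_j,c_0\}$. Hence Propositions~\ref{pro:outer} and~\ref{pro:small} have the following consequence.
\begin{equation}
\label{eq:regular}
\hbox{For all $c,\delta>0$ and large $j$, every scale in $[c\,d_j,1]$ is $\delta$-regular.}
\end{equation}
We measure the size of $E$ outside a ball by
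\[
\Theta(r)=\max_{\rho\ge r}\,\rho^{5/2}|E|\,.
\]
This is positive for small $r$. Indeed, otherwise $E\equiv0$ by analyticity, and $M$ would be a hemisphere.

\begin{lemma}
\label{lem:decay}
There are $\delta_0,C_0>0$ such that, if $r\le1/C_0$ and all scales in $[r,1]$ are $\delta_0$-regular, then the maximum defining $\Theta(r)$ is attained at a point where $\rho\le C_0r$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of solutions and of radii $r$, with $\delta_0\to0$, whose maximum points $y$ satisfy $\rho(y)/r\to\infty$. At scale $\min\{\rho(y),1\}$, they subconverge smoothly to a model minus its marked point. Divide $E$ by $|E|(y)$. By elliptic estimates for the equation $\delta W^+=0$, these tensors subconverge to a nonzero field with $|\Phi|\le C\rho^{-5/2}$ everywhere. This contradicts Proposition~\ref{pro:Liouville}$(i)$.
\end{proof}

We fix a small $\delta\le\delta_0$, and let $r_j$ be the infimum of the numbers $r$ such that all scales in $[r,1]$ are $\delta$-regular. Then $r_j>0$, and $r_j/d_j\to0$ by~\eqref{eq:regular}. Lemmas~\ref{lem:decay} and~\ref{lem:interior} give
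\begin{equation}
\label{eq:decay}
\rho^2|E|\le C\,(r_j/\rho)^{1/2}\qquad\hbox{for }\rho>r_j\,.
\end{equation}

\begin{proposition}
\label{pro:inner}
At scale $r_j$, a subsequence converges smoothly, up to the horizon $\Sigma_1$, to a Schwarzschild solution of positive mass. At any scale $s_j$ with $s_j/r_j\to\infty$ and $s_j/d_j\to0$, a subsequence converges to the model $\R^3$. In this case $\Sigma_1$ shrinks to $o$, and the convergence is smooth away from $o$.
\end{proposition}

\begin{proof}
We work at a scale $s_j\ge r_j$ with $s_j/d_j\to0$, and use rescaled quantities throughout. We normalize the lapse at a point where $\rho=2$, and let $X$ be a measured Gromov--Hausdorff limit based at $p$.

\smallskip
\noindent\emph{Step 1: the end of $X$.}
All scales larger than $s_j$ are $\delta$-regular, and $\Sigma_0$ escapes to infinity. So the convergence is smooth on $\{\rho>1\}$. Outside a compact set, $X$ consists of one end diffeomorphic to $\mathbb S^2\times(0,\infty)$, with Euclidean volume growth. On this end, using~\eqref{eq:decay} and the smallness of $\delta$,
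\[
\na^2u=u\,\Ric\,,\qquad\Delta u=0\,,\qquad|\Ric|\le C\rho^{-5/2}\,,\qquad\rho\,|\na\log u|\le1/4\,.
\]
The last inequality shows that $u$ grows at most like $\rho^{1/4}$ relative to its value at any given point, and that $|\na u|\to0$. Integrating $\na^2u$ from infinity, we get $|\na\log u|\le C\rho^{-3/2}$. Hence $u$ has a positive limit at infinity, and we renormalize the lapses so that this limit is $1$. By~\cite{BKN} the end is asymptotically flat. By~\cite{Bar},
\begin{equation}
\label{eq:AF}
u=1-\frac m{|x|}+o(|x|^{-1})\,,\qquad|\na u|=\frac{|m|}{|x|^2}+o(|x|^{-2})
\end{equation}
for some $m\in\R$.

Apply Lemma~\ref{lem:sup} to $\Omega_R=\{\rho\le R\}$, and let first $j\to\infty$, then $R\to\infty$. Since $s_j\to0$, we obtain
\begin{equation}
\label{eq:sup}
\limsup_{j\to\infty}\,\max_{\Omega_R}u_j\le1\qquad\hbox{for every }R\,.
\end{equation}
Thus $1-u$ is a nonnegative harmonic function on the end, and so either $u\equiv1$ there, or $m>0$. Let $\kappa_j$ be the rescaled surface gravity of $\Sigma_1$. By Proposition~\ref{pro:small}, $\Sigma_1$ has the larger surface gravity, so that $|\na u_j|\le\kappa_j$.

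\smallskip
\noindent\emph{Step 2: the case $u\equiv1$.}
The end is then isometric to the exterior of a ball in $\R^3$, with the Lebesgue measure. Shortest paths between antipodal points going to infinity must meet a fixed compact set, since otherwise they would be straight segments avoiding the ball. Hence $X$ contains a line, and it splits by (R1). The translations of the factor $\R$ move every compact set into the end. So $X$ is locally Euclidean, and therefore $X=\R^3$.

As in Proposition~\ref{pro:outer}, the convergence is smooth away from the limit of $\Sigma_1$, and $u_j\to1$ there. Since $u_j=0$ on $\Sigma_1$, we must have $\kappa_j\to\infty$. Proposition~\ref{pro:gradient} on $\Omega_R$, together with~\eqref{eq:sup}, gives $K\ge c\kappa_j^2$ on $\Sigma_1$. Thus $\Sigma_1$ shrinks to a point.

If $s_j/r_j\to\infty$, the end is flat by~\eqref{eq:decay}, so we are in this case. This proves the second claim. If $s_j=r_j$, this case cannot occur, because all scales in $[r_j/2,r_j]$ would be $\delta$-regular for large $j$.

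\smallskip
\noindent\emph{Step 3: the case $m>0$.}
Here we use the two opposite inequalities that underlie Israel's theorem~\cite{Isr,Rob}. By~\eqref{eq:BG}, $\mu(\Omega_R)$ is bounded. Integrating $\Delta u_j=-3s_j^2u_j$ therefore gives
\[
\kappa_j|\Sigma_1|\to4\pi m\,.
\]
Since $u$ is not constant, $\kappa_j\ge c>0$. In the original units this means that $\kappa_1/\max_{\Omega_R}u\to\infty$. So for any fixed $\tau$ and $\eta$, Proposition~\ref{pro:gradient} applies on $\Omega_R$ when $R$ and $j$ are large. By the Gauss--Bonnet theorem $4\pi\ge c\kappa_j^2|\Sigma_1|$, so $\kappa_j$ is bounded, and we may assume that $\kappa_j\to\kappa>0$. Letting $\tau\to1/4$ and $\eta\to0$, we obtain
\[
|\na u|^2\le\kappa^2(1-u^2)^4\quad\hbox{on the end}\,,\qquad\liminf_{j\to\infty}\,\min_{\Sigma_1}K\ge4\kappa^2\,.
\]
The first inequality and~\eqref{eq:AF} give $4m\kappa\ge1$. Because $\Sigma_1$ is a single sphere, the second gives
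\[
4\pi=\int_{\Sigma_1}K\ge\big(4\kappa^2-o(1)\big)|\Sigma_1|=16\pi m\kappa-o(1)\,.
\]
Hence $4m\kappa=1$, and
\begin{equation}
\label{eq:L1}
\int_{\Sigma_1}|K-4\kappa^2|\to0\,.
\end{equation}

Now take $\theta$ modulo $2\pi/\kappa_j$, so that $\bar g_j$ is smooth over $\Omega_R$. By~\eqref{eq:BG}, the $\bar g_j$-balls of radius $r\le1$ centered on $\Sigma_1$ have volume at least $cr^4$. We claim that the curvature is bounded on $\Omega_R$. If not, rescale again so that its maximum becomes $1$. By Lemma~\ref{lem:interior}, the maximum point stays at bounded distance from $\Sigma_1$. We obtain a smooth complete static limit with $\Lambda=0$, which is not flat and has a horizon. The integral in~\eqref{eq:L1} is scale invariant, so this horizon is flat. This contradicts Lemma~\ref{lem:horizon}.

Therefore the convergence is smooth up to $\Sigma_1$. The limit is an asymptotically flat static vacuum solution with a compact nondegenerate horizon, and so it is a Schwarzschild solution~\cite{Rob,BuM}.
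\end{proof}

\subsection{Uniqueness of small black holes}

We now follow the tensor $E$ outwards, from the black hole to the cosmological horizon.

\begin{proposition}
\label{pro:det}
Along a subsequence, $\det E<0$ everywhere on $M_j$.
\end{proposition}

\begin{proof}
By~\eqref{eq:regular} and Proposition~\ref{pro:inner}, at any scale $s_j\le1/C_0$ with $s_j/r_j\to\infty$, the solutions subconverge to a model. Suppose that, for some $b>0$, the doubling inequality
\begin{equation}
\label{eq:doubling}
\Theta(r/2)\le2^b\,\Theta(r)
\end{equation}
holds for all $r\in[s_j',s_j)$, where $s_j'/s_j\to0$. Then the endomorphisms $s_j^{5/2}E/\Theta(s_j)$ subconverge to a field $\Phi$ on the model, with
\[
|\Phi|\le\rho^{-5/2}\quad\hbox{for }\rho\ge1\,,\qquad|\Phi|=O(\rho^{-5/2-b})\quad\hbox{as }\rho\to0\,.
\]
By Lemma~\ref{lem:decay}, $\Phi\ne0$, and the ratios $\Theta(s_j/2)/\Theta(s_j)$ converge to the same ratio for $\Phi$. By Proposition~\ref{pro:Liouville}$(ii)$, $\Phi$ is a nonzero multiple of $\mathcal C$ in two cases: when $b=1$ and $o$ is interior, and when $b=4$ and $o$ is on the boundary.

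\smallskip
\noindent\emph{Scales up to $d_j$.}
On the Schwarzschild solution, $|E|$ is asymptotic to a multiple of $\rho^{-3}$, so the ratio $\Theta(r/2)/\Theta(r)$ tends to $2^{1/2}$ as $r\to\infty$. By Proposition~\ref{pro:inner} and Lemma~\ref{lem:decay}, there is $L$ such that, for every $L'>L$ and large $j$, inequality~\eqref{eq:doubling} holds with $b=1$ on $[Lr_j,L'r_j]$.

Let $s_j$ be the infimum of the scales in $[Lr_j,1/C_0]$ at which it fails, or $1/C_0$ if there are none. Then $s_j/r_j\to\infty$. Suppose that $s_j/d_j\to0$. The limit field is then a multiple of the Coulomb field of $\R^3$, whose ratio is $2^{1/2}$. But the choice of $s_j$ forces this ratio to be at least $2$. Hence~\eqref{eq:doubling} holds with $b=1$ on $[Lr_j,c\,d_j]$, for some $c>0$. Consequently, at scale $c\,d_j$, and at every smaller scale that is large compared with $r_j$, the normalized tensors $E$ subconverge to a nonzero multiple of $\mathcal C$.

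\smallskip
\noindent\emph{Scales beyond $d_j$.}
This step is needed only if $d_j\to0$. In that case the limit at scale $c\,d_j$ is a half-space with an interior marked point. Its Coulomb field decays like $\rho^{-6}$, so the ratio tends to $2^{7/2}<2^4$ at large scales. We repeat the previous argument with $b=4$, starting from a large multiple of $d_j$. A first failure at a scale tending to zero would produce the Coulomb field of a half-space with $o$ on the boundary. The ratio of this field is exactly $2^{7/2}$, a contradiction. So~\eqref{eq:doubling} holds with $b=4$ up to a fixed scale $c'>0$. At scale $c'$, and at every smaller scale that is large compared with $d_j$, the normalized tensors again subconverge to a nonzero multiple of $\mathcal C$.

\smallskip
Suppose now that $\det E(y_j)=0$ for some points $y_j\in M_j$. If $\rho(y_j)/r_j$ is bounded, this contradicts the convergence to the Schwarzschild solution, on which $\det E<0$. Otherwise, $\rho(y_j)$ is comparable to one of the scales above, and we contradict $\det\mathcal C\ne0$. Thus $\det E$ has no zeros for large $j$. It is negative on $\Sigma_1$, and $M_j$ is connected.
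\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If the theorem were false, there would be a sequence as at the beginning of this section, none of whose members is a Schwarzschild--de Sitter solution. By Proposition~\ref{pro:det} and Theorem~\ref{thm:criterion}, infinitely many of them are covered by a Schwarzschild--de Sitter solution or by the Nariai solution. The second case is excluded by $|\Sigma_0|>4\pi/3$. In the first case, a nontrivial deck transformation would preserve each horizon and act freely on it. It would therefore be the antipodal map of $\mathbb S^2$, which reverses the orientation. So the covering is trivial, a contradiction.
\end{proof}

\section{Larger masses}
\label{sec:open}

Smallness of the mass enters the proof only through the volume estimate~\eqref{eq:volume}. Theorem~\ref{thm:criterion} does not need it, and shows that a static solution whose metric is $C^2$-close to any Schwarzschild--de Sitter metric belongs to the same family. More precisely, it suffices that the eigenvalues of $E$ differ from $mr^{-3}(-2,1,1)$ by less than $mr^{-3}$ at each point.

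The natural conjecture is that Theorem~\ref{thm:main} holds with $4\pi-\ep$ replaced by $4\pi/3$, which is the range of areas of the cosmological horizons of the models. For a connected boundary, an area greater than $4\pi/3$ is known to force the de Sitter solution; see~\cite[Theorem D]{Amb} and~\cite{Far}. By Theorem~\ref{thm:criterion}, the conjecture is equivalent to the inequality $\det E<0$ for solutions with two horizons in that range. We have proved this inequality only near the de Sitter end of the range.

\end{document}
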